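\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oB}{\overline{B}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\BSO}{BSO}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lin}{Lin}

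\begin{document}

\title[A converse to Bott's vanishing theorem]{A converse to Bott's vanishing theorem and the normal bundles of foliated spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to Bott's vanishing theorem, in the full range of degrees, for every odd codimension \(q\). An oriented bundle of rank \(q\), over a finite complex of any dimension, is normal to a smooth Haefliger structure if its rational Pontryagin ring vanishes above degree \(2q\) at the level of cochains. On a closed formal manifold, a transversely oriented plane field of odd codimension \(q\ge 3\) is therefore homotopic to a foliation if and only if the Pontryagin ring of its normal bundle vanishes above degree \(2q\).

A weaker statement holds in even codimension. Together they show that \(\pi_k(B\Gamma_q^+)\to\pi_k(\BSO(q))\) is split surjective for all \(k\) and \(q\), and that \(\SO(q)\to F\Gamma_q\) is null-homotopic. This answers questions of McMillan and of Vogt.
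\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The lifting problem}
One of the oldest questions about foliations asks which plane fields can be deformed to integrable ones. Haefliger and Thurston reduced it to a question about vector bundles. A plane field of codimension \(q\ge2\) on a closed manifold is homotopic to a foliation exactly when its normal bundle is the normal bundle of a Haefliger structure \cite{Th2}. For transversely oriented plane fields, the problem is thus to decide which maps lift in the fibration
\[ F\Gamma_q\to B\Gamma_q^+\xrightarrow{\ \nu\ }\BSO(q). \]
All Haefliger structures in this paper are of class \(C^\infty\).

There is a classical necessary condition and a classical sufficient one. Bott \cite{Bott} proved that the rational Pontryagin ring of a bundle that lifts must vanish above degree \(2q\). Since his argument takes place among differential forms, Massey products vanish too \cite{Sh}. In the other direction, \(F\Gamma_q\) is \((q+1)\)-connected \cite{Th1}, so every bundle over a complex of dimension at most \(q+2\) lifts. Our aim is to close the gap between the two.

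\subsection{A converse to Bott's theorem}
Let \(A_q\) be the quotient of \(H^*(\BSO(q);\Q)\) by the Pontryagin monomials of degree at least \(2q\) and, when \(q\) is even, by the products \(e\,p_j\) with the Euler class. When \(q\) is odd no monomial has degree \(2q\), so that
\[ A_q=\Q[p_1,\dots,p_{(q-1)/2}]/(\text{degree}>2q) \]
is precisely Bott's truncation.

\begin{definition}
An oriented bundle of rank \(q\) over \(X\) satisfies \emph{Bott's condition} if its characteristic map \(H^*(\BSO(q);\Q)\to A_{PL}(X)\), to the rational polynomial forms on \(X\), factors through \(A_q\) in the homotopy category of commutative differential graded algebras.
\end{definition}

\begin{theorem}\label{thm: main}
Let \(q\ge3\). An oriented bundle of rank \(q\) over a finite complex that satisfies Bott's condition is the normal bundle of a Haefliger structure.
\end{theorem}

There is no hypothesis on the dimension or the fundamental group of the base, and none on torsion. For odd \(q\), the same condition with real coefficients is necessary, by Bott's argument.

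\subsection{Application to plane fields}
In many cases the difference between real and rational coefficients disappears, and we get a complete answer.

\begin{corollary}\label{cor: plane fields}
Consider a transversely oriented plane field of odd codimension \(q\ge3\) on a closed manifold \(M\), with normal bundle \(\xi\).
\begin{enumerate}
\item If \(M\) is formal, or if \(q=3\), the plane field is homotopic to a foliation if and only if the rational Pontryagin ring of \(\xi\) vanishes above degree \(2q\).
\item If \(\dim M\le 4q+1\), it is homotopic to a foliation if and only if \(\xi\) satisfies Bott's condition.
\end{enumerate}
\end{corollary}

Formal manifolds include compact K\"ahler manifolds, compact symmetric spaces, and their products.

\subsection{Application to foliated spheres}
McMillan \cite{Mc} describes \(\pi_k(B\Gamma_q^+)\) as the group of foliated \(k\)-spheres under connected sum, and shows that it contains the obstruction to foliation surgery. He asks whether the normal bundle homomorphism is onto for every \(k\), as it is for \(k\le q+2\). Earlier, Vogt had asked the stronger question whether the map \(\SO(q)\to F\Gamma_q\), which rotates the framing of the trivial structure, is null-homotopic (\cite[Problem F.2.1]{La}; see \cite{Na2}). Both answers are affirmative.

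\begin{theorem}\label{thm: spheres}
For every \(q\), the map \(\SO(q)\to F\Gamma_q\) is null-homotopic and \(\Omega B\Gamma^+_q\simeq \SO(q)\times\Omega F\Gamma_q\). In particular \(\nu_*\) is split surjective, and
\[ \pi_k(B\Gamma_q^+)\cong\pi_k(\BSO(q))\oplus\pi_k(F\Gamma_q)\quad\text{for all }k. \]
\end{theorem}

\subsection{The method}
We prove no new connectivity for \(F\Gamma_q\). Instead we kill the particular obstructions that arise inside explicit solvable groups.

A rotation of a plane is a commutator as soon as its angle may depend on one further coordinate. Used repeatedly, this produces one power of the Euler class of the plane for each coordinate that is spent. To reach Bott's bound we must also spend the coordinates of planes that are themselves being rotated. Section \ref{sec: groups} shows that this is possible in homology: with Gaussian coefficients, \(z\) and \(\bar z\) behave as two independent coordinates, however the \(z\)-plane is twisted. Section \ref{sec: torus} assembles these groups into a homological lift over a large piece of the classifying space of the maximal torus. Section \ref{sec: lifts} lifts the torsion part of \(\BSO(q)\) using flat bundles, and combines the two lifts.

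\subsection{Previous work}
Haefliger and Thurston conjectured that \(F\Gamma_q\) is \(2q\)-connected. Obstruction theory would then lift all bundles over complexes of dimension at most \(2q+1\). A preprint \cite{Me2} announced \((2q-1)\)-connectivity, but the later problem list \cite{NY} records only Thurston's bound, and that is all we use.

Several of our ingredients are old. Bott and Heitsch \cite{BH} used rotations of finite order to show that Bott's theorem fails integrally. Milnor \cite{Mi} showed that the mod \(p\) homology of \(BG\), for a compact Lie group \(G\), is carried by flat bundles. Closest to Section \ref{sec: torsion}, Nariman \cite{Na1} used rotations in codimension two to split, after \(p\)-completion, the map of Thom spectra induced by \(\nu\). To obtain an unstable section in every codimension we use the decomposition of Jackowski, McClure and Oliver \cite{JMO}. Killing homology by a dilation is a standard device for affine groups, and damping a rotation along the radius goes back to Thurston \cite{Th2}.

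\section{Basic Notions}\label{sec: basic}

\subsection{Framed Haefliger structures}
We write \(\Delta^m\) for the affine hull of the standard simplex, and \(\Sing\) for the simplicial set of smooth simplices. For a Euclidean space \(V\) of dimension \(q\), let \(\F(V)\) be the simplicial set whose \(m\)-simplices are the germs along \(\Delta^m\times\{0\}\) of codimension-\(q\) foliations of \(\Delta^m\times V\) transverse to the slices \(\{x\}\times V\). This is the usual model of \(F\Gamma_q\) by microfoliations \cite{Ha,Me1}. The simplicial group \(\Sing\SO(V)\) acts on it, with homotopy quotient \(B\Gamma_q^+\). Thurston's theorem says that
\begin{equation}\label{eq: connectivity}
\F(V)\text{ is }(\dim V+1)\text{-connected}.
\end{equation}
There are products \(\F(V)\times\F(V')\to\F(V\oplus V')\). The product with the horizontal foliation gives an inclusion \(\F(V)\subset\F(V\oplus V')\).

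Suppose a group \(G\), possibly of infinite dimension, acts smoothly on \(V\). Put \(\oB G=G\backslash\Sing G\). A simplex \(g\) determines the foliation by level sets of \((x,v)\mapsto g(x)v\), and this defines a map \(\oB G\to\F(V)\). If \(G\) is smoothly contractible, \(\oB G\) is a classifying space for the discrete group \(G\).

\subsection{The stable obstruction}
Throughout, \(R=\Z[i]\) and \(\K=\Q(i)\), and \(C(Y)\) denotes normalized chains with coefficients in \(R\).

Given a fibration over \(X\) with fiber \(Y\), let \(\cS(Y)\) be the bundle of spectra formed by the fibers of \(\Sigma^\infty_+Y\to\mathbb S\). Let \(\cH(Y)=\cS(Y)\wedge HR\) be the corresponding bundle of reduced chain complexes. The coboundary of the unit is a twisted cohomology class
\[ o\in H^1(X;\cS(Y)), \]
and we use the same letter for its image in \(H^1(X;\cH(Y))\). A section over a subcomplex \(X_0\) refines \(o\) to a relative class. Suppose \(Y\) is \(c\)-connected with \(c\ge1\), and the cells of \(X\) outside \(X_0\) have dimension at most \(2c+1\). By the Freudenthal theorem, the section then extends if and only if the relative class vanishes; see \cite{CJ} for the fiberwise theory.

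\subsection{A complex of products of spheres}
Fix \(n\ge1\). Until Section \ref{sec: lifts},
\[ V=V_0\oplus V_1\oplus\dots\oplus V_n,\qquad V_0=\R,\quad V_1=\dots=V_n=\C, \]
and \(T=U(1)^n\) acts by rotating the complex summands. The \emph{coordinates} of \(V\) are the \(2n+1\) functions \(z_0,z_1,\bar z_1,\dots,z_n,\bar z_n\).

Let \(U=U_1\sqcup\dots\sqcup U_n\) be a set of \emph{labels}, with \(|U_j|=2n\). Put \(t(u)=j\) for \(u\in U_j\), and \(J_j=J\cap U_j\) for \(J\subset U\). The product \((\C P^1)^U\) has one cell of dimension \(2|J|\) for each \(J\subset U\). Let \(Q\) be the subcomplex of cells with
\[ \textstyle\sum_j\lceil |J_j|/2\rceil\le n. \]
Let \(L_j\) be the tensor product of the Hopf bundles of the factors in \(U_j\). These line bundles define a map \(Q\to BT\).

If \(\Sing T\) acts on \(Y\), the shuffle product with the fundamental loop of the \(j\)th circle is an operator \(\ell_j\) of degree one on \(C(Y)\). These operators square to zero, and anticommute with each other and with \(\partial\). The principal bundle over \(Q\) contained in \((S^3)^U\) has one free equivariant cell for each \(J\). So the twisted cohomology of \(Q\) is computed by cochains \(J\mapsto c(J)\in C(Y)\), with
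\begin{equation}\label{eq: D}
(Dc)(J)=\partial c(J)-\sum_{u\in J}\ell_{t(u)}\,c(J\setminus u).
\end{equation}

Consider the equivariant map \(\iota\colon\oB T\to\F(V)\). Its source is a classifying space for the discrete group \(\R^n\), so \(H^1(Q;\cH(\oB T))\) is a rational vector space. The next two sections prove the following.

\begin{theorem}\label{thm: torus}
For every integer \(N\ge1\), the class \(\iota_*(o/N)\in H^1(Q;\cH(\F(V)))\) is zero.
\end{theorem}

The freedom to divide by \(N\) is what will give integral conclusions.

\section{Triangular Groups}\label{sec: groups}

\subsection{Assignments}
Let \(J\subset U\), and let \(\sigma\) be a partial function from the set of coordinates to \(J\). Form a directed graph on \(\{0,\dots,n\}\), with an arrow \(j\to t(u)\) whenever \(\sigma\) sends a coordinate of \(V_j\) to \(u\).

\begin{definition}
The function \(\sigma\) is an \emph{assignment} if its graph has no directed cycles or loops. An index \(j\) is a \emph{source} if an arrow leaves it. It is an \emph{ancestor} of \(k\) if a path of positive length leads from \(j\) to \(k\). A label \(u\in J\) is \emph{terminal} if \(t(u)\) is not a source.
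\end{definition}

For a set \(S\) of indices, let \(\cO(S)\) be the ring of smooth complex functions on \(V\) that depend only on the summands indexed by ancestors of elements of \(S\). Let \(S_u\) be the set of indices of the coordinates in \(\sigma^{-1}(u)\). Define
\[ P_u=\cO(S_u)[\sigma^{-1}(u)], \]
the ring of functions generated by \(\cO(S_u)\) and those coordinates. If nothing is assigned to \(u\), then \(P_u=\C\).

Let \(G(J,\sigma)\) consist of the following transformations of \(V\times\C^J\):
\begin{equation}\label{eq: group}
z_j\mapsto r_j\exp\Big(2\pi i\sum_{u\in J_j}\operatorname{Re}f_u\Big)z_j+a_j,\qquad w_u\mapsto w_u+f_u.
\end{equation}
Here \(f_u\in P_u\), \(r_j>0\) and \(a_j\in\cO(\{j\})\), with \(a_0\) real. We require \(r_j=1\) and \(a_j=0\) unless \(j\) is a source.

Each new coordinate is an affine function of the old one, with coefficients depending on its ancestors. Substitution therefore preserves every \(\cO(S)\) and every \(P_u\). As the graph has no cycles, inverses can be found one summand at a time, and \(G(J,\sigma)\) is a group. It acts on \(V\), and it grows with \(J\) and \(\sigma\). A simplex in it is smooth if its parameters are smooth and have bounded polynomial degree. The parameters range over a convex set, so the group is smoothly contractible.

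The constants \(\C\subset P_u\) form a subgroup, in which \(\Z[i]\) is central in \(G(J,\sigma)\). Right multiplication thus defines an action of \(\Sing T_u\) on \(\oB G(J,\sigma)\), where \(T_u=\C/\Z[i]\). These actions commute with each other. Through the real part, they cover the action of \(\Sing T\) on \(\F(V)\).

\subsection{The linear part}
If \(u\) is terminal, no other parameter of a composite depends on \(f_u\), and \(f_u\) itself composes linearly. Multiplying \(f_u\) by a complex constant is then an endomorphism of \(G(J,\sigma)\). Let \(\epsilon_u\) and \(\psi_u\) be the endomorphisms given by the constants \(0\) and \(\lambda=1+i\). For a complex \(C\) on which they act, define
\[ \Lin_u C=\text{the homotopy fiber of }\ \ker\epsilon_u\to(\ker\epsilon_u)[(\psi_u-\lambda)^{-1}], \]
realized as the shifted mapping cone. This is an exact functor, it preserves torsion-freeness, and it has a natural map to \(C\). Put
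\[ K(J,\sigma)=\Big(\prod_{u\text{ terminal}}\Lin_u\Big)\,C(\oB G(J,\sigma)). \]
Enlarging \(\sigma\) shrinks the set of terminal labels. So \(K(J,\sigma)\) is a functor of \(\sigma\), with compatible maps
\[ \rho\colon K(J,\sigma)\to C(\F(V)). \]

\begin{lemma}\label{lem: acyclic}
Let \(J\ne\emptyset\). The homology of \(K(J,\emptyset)\) is a rational vector space concentrated in degree \(|J|\). If \(\sigma\ne\emptyset\), then \(K(J,\sigma)\) is acyclic.
\end{lemma}

\begin{proof}
Let \(J'\) be the set of terminal labels. Then \(G(J,\sigma)=\big(\bigoplus_{u\in J'}P_u\big)\rtimes G'\), where \(G'\) is defined by \(f_u=0\) for \(u\in J'\). The reduced homology of \(P_u\) with coefficients in \(R\) is
\[ \Lambda_\K^{>0}(P_u\otimes_\Q\K)=\Lambda^{>0}_\K(P_u\oplus\overline{P_u}). \]
On \(\Lambda^aP_u\otimes\Lambda^b\overline{P_u}\), the map \(\psi_u\) is the scalar \(\lambda^a\bar\lambda^b\). This equals \(\lambda\) only for \((a,b)=(1,0)\). By exactness of \(\Lin_u\),
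\[ H_*(K(J,\sigma))\cong H_{*-|J'|}(G';\cN),\qquad \cN=\bigotimes_{u\in J'}P_u, \]
with the tensor product taken over \(\K\). If \(\sigma\) is empty, then \(J'=J\) and \(G'\) is trivial, which proves the first claim.

Otherwise, choose a source \(j\) from which no arrow leads to a source. Then \(j\) is not an ancestor of any source, and no parameter of an element of \(G'\) depends on \(V_j\). Hence the elements whose only nontrivial parameters are \(a_j\) and \(r_j\) form a normal subgroup \(A\rtimes\R_{>0}\) of \(G'\), with \(A\) the group of translations. It suffices to prove that \(H_*(A\rtimes\R_{>0};\cN)=0\).

Let \(\Xi\ne\emptyset\) be the set of coordinates of \(V_j\) on which \(\sigma\) is defined. Each occurs as a polynomial variable in exactly one factor of \(\cN\), and \(\cN\) has no other dependence on \(V_j\). Thus
\[ \cN=\cN_0\otimes_\K\K[\Xi], \]
where \(\cN_0\) is fixed by \(A\rtimes\R_{>0}\). Let \(A_0\subset A\) be the group of constant translations by \(\Q(i)\), or by \(\Q\) if \(j=0\). It acts on the second factor only.

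The homology of a lattice in \(A_0\) is computed by the Koszul complex of the operators \(\exp(\partial_a)-1\), for \(a\) in a basis. These differ from the derivatives \(\partial_a\) by commuting invertible operators. After a \(\K\)-linear change of basis, we obtain the Koszul complex of \(\partial/\partial z_j\) and \(\partial/\partial\bar z_j\), or of \(\partial/\partial z_0\) alone. A derivative in a variable of \(\Xi\) is onto, with kernel the polynomials free of that variable. A derivative in a variable outside \(\Xi\) is zero. Passing to the union of the lattices, we find that \(H_0(A_0;\cN)=0\) and that
\[ \Lambda^m_\Q A_0\otimes\cN_0=H_m(A_0;\cN_0)\to H_m(A_0;\cN) \]
is onto for all \(m\).

So the dilation \(\delta\) of \(V_j\) by \(2\) acts on \(H_m(A_0;\cN)\) as the scalar \(2^m\). Since \(\delta\) conjugates \(a\in A\) to \(2a\), these two elements act alike, and \(A\) acts trivially on this group. The Hochschild--Serre spectral sequence for \(A_0\subset A\) therefore starts from the groups
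\[ \Lambda^l_\Q(A/A_0)\otimes H_m(A_0;\cN),\qquad m\ge1, \]
on which \(\delta\) acts by \(2^{l+m}\ne1\). Thus \(\delta-1\) is invertible on \(H_*(A;\cN)\). As \(\delta\) is central in \(\R_{>0}\), we get \(H_*(\R_{>0};H_*(A;\cN))=0\).
\end{proof}

\subsection{Loops and products}
Write \([a]\) for the loop \(x\mapsto xa\) in \(T_u\). The class of the cycle \([1]-i[i]\in C_1(\Sing T_u)\) is an eigenvector of \(\psi_u\) with eigenvalue \(\lambda\). So this cycle lifts to a cycle of \(\Lin_uC(\Sing T_u)\), and we fix such a lift. For an assignment \(\sigma\) with values in \(J\setminus u\), define
\[ \ell_u\colon K(J\setminus u,\sigma)\to K(J,\sigma) \]
to be the action of the lift if \(u\) is terminal, and of the cycle itself if not. These operators have degree one and are natural in \(\sigma\). They anticommute with \(\partial\) and with each other. The real part of the loop \([i]\) is degenerate, so \(\rho\ell_u=\ell_{t(u)}\rho\).

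Suppose that \(J\) and \(J'\) are disjoint. If the groups \(G(J,\sigma)\) and \(G(J',\sigma')\) move disjoint sets of summands, or if both assignments are empty, their product is \(G(J\cup J',\sigma\cup\sigma')\). The shuffle map then gives a product \(\times\) on the complexes \(K\), compatible with the operators \(\ell_u\).

\subsection{Combining assignments}
Choose a subset \(J^z\subset J\) for each coordinate \(z\). Call a partial function \emph{allowed} if \(\sigma(z)\in J^z\) wherever it is defined. Assume that all allowed functions are assignments, and form the homotopy colimit over them,
\begin{equation}\label{eq: hocolim}
\M=\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_l}K(J,\sigma_0)[l].
\end{equation}
The operators \(\ell_u\), the products and the map \(\rho\) all pass to homotopy colimits. Here \(\rho\) is zero on the terms with \(l>0\).

\begin{lemma}\label{lem: join}
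If \(J\ne\emptyset\), and \(m\) of the sets \(J^z\) are nonempty, then the homology of \(\M\) is concentrated in degree \(|J|+m\).
\end{lemma}

\begin{proof}
By Lemma \ref{lem: acyclic}, the terms with \(\sigma_0\ne\emptyset\) form an acyclic subcomplex. The quotient is \(K(J,\emptyset)\) tensored with the augmented chain complex, shifted up by one, of the poset of nonempty allowed assignments. This is the face poset of the join of \(m\) nonempty finite sets. Its reduced homology is free and concentrated in degree \(m-1\).
\end{proof}

\section{Homological Lifts over the Maximal Torus}\label{sec: torus}

We fix \(N\) and solve \(Dc=0\) one cell at a time. The coordinates of a summand that is not being rotated should be available to every label. Those of a rotated summand must be restricted, to avoid cycles. We first enlarge \(Q\) so as to have room to pass between these two rules.

\subsection{Cells and coefficients}
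Attach an arc to the base point of each \((\C P^1)^{U_j}\), and take the product over \(j\). A cell of the product is a tuple \(s=(s_1,\dots,s_n)\). Each \(s_j\) is the free end of the arc, the arc itself, or a subset \(J_j\subset U_j\), the empty subset being the base point. Write \(J(s)\) for the union of these subsets. If \(s\) has \(a\) arcs, then \(\dim s=2|J(s)|+a\).

The \emph{weight} \(w(s)\) is the sum of the weights of the entries. The free end has weight \(0\), the arc and the base point have weight \(1\), and a nonempty \(J_j\) has weight \(\lceil|J_j|/2\rceil\). Let \(Q^m_k\) be the subcomplex of cells of weight at most \(m\) having no labels in \(U_j\) for \(j>k\). Collapsing the arcs gives a map \(Q^n_n\to Q\). The cells over a given cell of \(Q\) form a star-shaped subcomplex of a cube, so this map is an isomorphism on twisted cohomology.

Call \(j\) \emph{idle} in \(s\) if \(s_j\) is the base point and \(j>t(u)\) for all \(u\in J(s)\). We attach three complexes to \(s\).
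\begin{enumerate}
\item \(\M(s)\) is the complex \eqref{eq: hocolim} for \(J=J(s)\) and the following rule. If \(s_j\) is the arc or its free end, the coordinates of \(V_j\) may go to any label. Otherwise they may go to the labels \(u\) with \(t(u)>j\). The coordinate \(z_0\) is not used.
\item \(\M^+(s)\) is defined in the same way, except that \(z_0\) may go to any label.
\item \(\cC(s)=C(\F(V_s))\), where \(V_s\subset V\) is obtained by omitting the idle summands.
\end{enumerate}
The allowed functions are assignments, since an arrow between two indices that carry labels increases the index. The groups involved ignore idle summands, so there are maps
\[ \M(s)\subset\M^+(s)\xrightarrow{\ \rho\ }\cC(s). \]

In each of the three systems, replacing an arc of \(s\) by one of its ends gives a subcomplex. Also \(\ell_u\) maps the complex of \(s\setminus u\) to that of \(s\); on \(\cC\) it means \(\ell_{t(u)}\). A cochain of degree \(r\) assigns to each \(s\) a chain of degree \(\dim s-r\) in the complex of \(s\). The differential extending \eqref{eq: D} is
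\[ (Dc)(s)=\partial c(s)-(-1)^rc(\partial s)-\sum_{u\in J(s)}\ell_u\,c(s\setminus u), \]
where \(\partial s\) is the cellular boundary.

\begin{lemma}\label{lem: count}
If \(J(s)\ne\emptyset\), then \(\M(s)\) has no homology below degree
\[ \dim s+2(n-1-w(s)). \]
The bound increases by one if some \(|J_j|\) is odd, and by a further one for \(\M^+(s)\).
\end{lemma}

\begin{proof}
Let \(s\) have \(a\) arcs and \(b\) idle indices. The complex coordinates with no allowed label are those of the idle summands and of the last summand that carries labels. So Lemma \ref{lem: join} applies with \(m=2n-2-2b\) for \(\M(s)\), and with one more for \(\M^+(s)\). The definition of weight gives \(|J(s)|+a+2b\le2w(s)\), strictly if some \(|J_j|\) is odd. The claim follows.
\end{proof}

\subsection{Solutions}
By Lemma \ref{lem: acyclic}, the class of \(\ell_u1\) in \(H_1(K(\{u\},\emptyset))\) is divisible by \(N\). Choose a \(2\)-chain \(\gamma_u\) with \(\partial\gamma_u\equiv\ell_u1\) modulo \(N\). Define a cochain \(c^0\) with values in \(\M\) by
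\[ c^0(s)=\prod_{u\in J(s)}\gamma_u\ \in K(J(s),\emptyset) \]
if \(s\) has no arcs, and by zero otherwise. Then \(Dc^0\equiv0\) modulo \(N\). We also write \(c^0\) for its image under \(\rho\).

\begin{definition}
A \emph{solution} on a subcomplex is a cocycle \(c^0+N\alpha\), where \(\alpha\) vanishes on the cells without labels. Two solutions are \emph{homotopic} if they differ by \(ND\eta\), where \(\eta\) vanishes on the cells without labels.
\end{definition}

All our complexes are torsion-free. So the obstruction to extending a solution over a cell \(s\) is a homology class of degree \(\dim s-1\), and the obstruction to extending a homotopy has degree \(\dim s\). If one of two homotopic solutions extends to a larger subcomplex, then so does the other, as one sees by extending \(\eta\) by zero.

By Lemma \ref{lem: count}, there is a solution \(\tau\) on \(Q_n^{n-1}\) with values in \(\M\). We fix it, and will extend \(\rho\tau\) over the cells of weight \(n\). These need two more degrees of connectivity. The coordinate \(z_0\) supplies one, and the next construction supplies the other.

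\subsection{Damping a rotation}
Fix \(k\ge1\), and consider cells \(s\) of \(Q_k^n\) with \(J_k\ne\emptyset\). In an allowed assignment, \(k\) is not a source. Choose a smooth function \(\chi\) equal to \(1\) near \(0\) and to \(0\) near \(1\). Multiplying the angle of rotation of \(z_k\) in \eqref{eq: group} by \(\chi(|z_k|)\) gives a new action \(g\mapsto g^\chi\) of \(G(J,\sigma)\) on \(V\). Let \(v_k\) be the vector \(1\in V_k\). The level sets of
\[ (x,y,v)\mapsto g(x)^\chi(v+y\,v_k) \]
define a homotopy \(\oB G(J,\sigma)\times\Delta^1\to\F(V_s)\), with parameter \(y\).

At \(y=0\) this is the original map. At \(y=1\) it factors through \(\epsilon_u\) for \(u\in J_k\), and so vanishes on \(K(J,\sigma)\). The homotopy is natural in \(\sigma\), and equivariant for \(T_u\) when \(u\notin U_k\). We obtain operators
\[ h\colon\M^+(s)\to\cC(s),\qquad \partial h+h\partial=\rho. \]
They commute with the inclusions, and anticommute with \(\ell_u\) for \(u\notin U_k\). Substituting in the formula for \(D\) gives the following.

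\begin{lemma}\label{lem: damping}
Let \(E\subset E'\) be subcomplexes of \(Q^n_k\). Suppose each cell \(s\) of \(E'\) outside \(E\) has \(J_k\ne\emptyset\), and has \(s\setminus u\in E\) for all \(u\in J_k\). Then every \(\M^+\)-valued cochain \(\alpha\) on \(E'\) that vanishes on \(E\) satisfies
\[ \rho\alpha=Dh\alpha+hD\alpha. \]
\end{lemma}

\subsection{The cells of top weight}

\begin{proposition}\label{prop: top}
For \(0\le k\le n\), the restriction of \(\rho\tau\) to \(Q_k^{n-1}\) extends to a solution on \(Q_k^n\) with values in \(\cC\).
\end{proposition}

\begin{proof}
For \(k=0\) there are no labels, and \(c^0\) is a solution. Let \(k\ge1\) and argue by induction. Let \(L^m\subset Q_k^m\) consist of the cells with at most two labels in \(U_k\). Let \(E'\) be the union of \(Q_k^{n-1}\) and the cells of \(Q_k^n\) with at least three such labels. These are subcomplexes, and
\[ Q_k^n=E'\cup L^n,\qquad E'\cap L^n=L^{n-1}. \]
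So we may extend over \(E'\) and \(L^n\) separately.

\emph{Extension over \(E'\).}
Let \(E\subset E'\) be the union of \(Q_k^{n-1}\) and the cells with \(|J_k|\) odd. It is a subcomplex, because removing a label from such a \(J_k\) of size at least three lowers the weight. By Lemma \ref{lem: count}, \(\tau\) extends to a solution \(c\) on \(E\) with values in \(\M^+\). Extend \(c\) to \(E'\) by \(c^0\). Then \(Dc\) is divisible by \(N\) and vanishes on \(E\). By Lemma \ref{lem: damping}, \(\rho c-hDc\) is a solution on \(E'\).

\emph{Two solutions for a single plane.}
Let \(Y\) be the \(4\)-skeleton of \((\C P^1)^{U_k}\), with cells \(I\subset U_k\), \(|I|\le2\). By \eqref{eq: connectivity}, \(\F(V_k)\) is \(3\)-connected. So there is a solution \(\theta\) on \(Y\) with values in \(C(\F(V_k))\).

For a second solution, attach to \(I\) the complex \eqref{eq: hocolim} in which only \(z_0\) is used, and may go to any label of \(I\). By Lemma \ref{lem: join}, there is a solution \(g\) with these coefficients on the \(2\)-skeleton. Extend it to \(Y\) by \(c^0\). As in the previous step,
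\[ \theta'=\rho g-hDg \]
is a solution on \(Y\), with values in \(C(\F(V_0\oplus V_k))\). Since \(\F(V_0\oplus V_k)\) is \(4\)-connected, \(\theta\) and \(\theta'\) are homotopic there.

\emph{Extension over \(L^n\).}
A cell of \(L^m\) outside \(Q^m_{k-1}\) has the form \((s',I)\), with \(I\ne\emptyset\) in the \(k\)th place. The cell \((s',\emptyset)\) has the same weight, and \(k\) is idle in it. So a solution \(c\) on \(Q^m_{k-1}\) extends to a solution \(c\boxtimes\theta\) on \(L^m\), by
\[ (c\boxtimes\theta)(s',I)=c(s',\emptyset)\times\theta(I). \]
By the inductive hypothesis, the solution \(\rho\tau\boxtimes\theta\) on \(L^{n-1}\) extends to \(L^n\). It remains to show that it is homotopic to \(\rho\tau\) on \(L^{n-1}\).

Since \(\tau\) does not use \(V_0\), we can also form \(\rho\tau\boxtimes\theta'\). It is homotopic to \(\rho\tau\boxtimes\theta\), by the product of \(\rho\tau\) with the homotopy just found. We can likewise form the \(\M^+\)-valued cochain \(c'=\tau\boxtimes g\). The damping homotopy affects only the second factor of this product, so
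\[ \rho\tau\boxtimes\theta'=\rho c'-hDc'. \]
Write \(\tau-c'=N\alpha\) on \(L^{n-1}\). Then \(\alpha\) vanishes on \(Q^{n-1}_{k-1}\), and is a cocycle on the cells with \(|I|\le1\). By Lemma \ref{lem: count}, \(\M^+(s)\) has no homology in degree \(\dim s\) for the cells with \(|I|=1\). So there is a cochain \(\eta\), supported on those cells, such that \(\alpha'=\alpha-D\eta\) is supported on the cells with \(|I|=2\). Now \(ND\alpha'=-Dc'\), and Lemma \ref{lem: damping} gives
\[ \rho\tau-\rho\tau\boxtimes\theta'=N(\rho\alpha-hD\alpha')=ND(\rho\eta+h\alpha'). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: torus}]
The groups \(G(J,\emptyset)\) act on \(V\) through \(T\). So \(c^0\) defines a cochain with values in \(C(\oB T)\) and augmentation \(1\). Its coboundary represents \(o\), and hence \(Dc^0/N\) represents \(o/N\). Proposition \ref{prop: top} gives a solution \(c^0+N\alpha\) on \(Q^n_n\) with values in \(C(\F(V))\). The cochain \(\alpha\) takes values in reduced chains, and \(Dc^0/N=-D\alpha\).
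\end{proof}

\section{From Homology to Haefliger Structures}\label{sec: lifts}

Let \(q\ge3\) and \(n=\lfloor(q-1)/2\rfloor\), so that \(T\subset\SO(2n+1)\subset\SO(q)\). Put
\[ B=\BSO(q),\qquad B'=\BSO(2n+1),\qquad F=F\Gamma_q. \]
Let \(\T\), \(\T'\) and \(\T''\) be the homotopy fibers of the rationalizations of \(B\), \(B'\) and \(BT\). Each is rationally acyclic, and maps to the corresponding classifying space by a mod \(p\) homology equivalence for every prime \(p\). The first two are simply connected. The third classifies the discrete torsion subgroup of \(T\), whose linear action gives a \emph{flat lift} \(\T''\to B\Gamma_q^+\).

\subsection{The torsion part}\label{sec: torsion}
A closed subgroup \(P\) of \(G=\SO(q)\) is \emph{\(p\)-stubborn} if it is an extension of a finite \(p\)-group by a torus, and \(N(P)/P\) is finite with no nontrivial normal \(p\)-subgroup. A maximal \(p\)-toral subgroup is an example, so some \(p\)-stubborn subgroup contains \(T\). Jackowski, McClure and Oliver \cite[Section 1, Theorem 1.4]{JMO} prove that the category of orbits \(G/P\), for \(p\)-stubborn \(P\), has finite morphism sets, and that
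\[ \operatorname{hocolim}\ EG\times_GG/P\to BG \]
is a mod \(p\) homology equivalence.

\begin{proposition}\label{prop: torsion}
The map \(\T\to B\) has a lift \(\phi\) to \(B\Gamma_q^+\) whose restriction to \(\T''\) is homotopic, through lifts, to the flat one.
\end{proposition}

\begin{proof}
Because the orbit category is discrete, we may form the same homotopy colimit with \(G\) and its orbits made discrete. Call it \(\mathcal Y_p\). The fiber of \(BP^\delta\to BP\) classifies a real vector space with the discrete topology, and so is mod \(p\) acyclic. Hence \(\mathcal Y_p\to B\) is a mod \(p\) homology equivalence. It factors through \(BG^\delta\), and therefore lifts to \(B\Gamma_q^+\). The map \(BT^\delta\to BG^\delta\) factors through \(\mathcal Y_p\).

Let \(E_p\to B\) be the fiberwise \(p\)-completion of \(\nu\). Its fiber \(F_p^\wedge\) is simply connected. The functors \(\operatorname{Hom}\) and \(\operatorname{Ext}\) from a \(\Z[1/p]\)-module into its homotopy groups vanish \cite[Chapter VI]{BK}. The integral homology of \((B,\mathcal Y_p)\) consists of such modules. By obstruction theory, the lift over \(\mathcal Y_p\) extends to a section of \(E_p\).

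Together these give a section of the fiber product \(\hat E\) of all the \(E_p\). The fiber of \(B\Gamma^+_q\to\hat E\) is that of \(F\to\prod_pF_p^\wedge\). It is simply connected, and its homotopy groups are rational vector spaces by the arithmetic square \cite{DDK}. So a map from a rationally acyclic space to \(\hat E\) lifts to \(B\Gamma_q^+\), uniquely up to homotopy. Existence gives \(\phi\), and uniqueness identifies it on \(\T''\).
\end{proof}

\subsection{The rational cells}

\begin{proposition}\label{prop: cells}
Let \((W,W_0)\to(B',\T')\) be a map from a finite CW pair whose relative cells have dimension at most \(4n+1\). Then the lift of \(W_0\to B\) given by \(\phi\) extends over \(W\).
\end{proposition}

\begin{proof}
Let \(\cS\) and \(\cH\) be obtained from \(\cS(F)\) and \(\cH(F)\) by killing their homotopy groups above degree \(4n\). The lift \(\phi\) defines a class
\[ \bar o\in H^1(B',\T';\cS). \]
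By \eqref{eq: connectivity} and the bound on the dimension, it suffices to show that \(\bar o\) vanishes on \((W,W_0)\). The integral homology of \((B',\T')\) is rational, so this cohomology group is uniquely divisible. Let \(o_N\) be the image of \(\bar o/N\) in \(H^1(B';\cS)\). We first show that \(o_N=0\).

Let \(\Pi\) be the finite group acting on \(Q\) that is generated by three kinds of maps: the permutations of each \(U_j\), the permutations of the sets \(U_j\), and complex conjugation on all the factors in one \(U_j\). It acts on the oriented bundle \(\R\oplus L_1\oplus\dots\oplus L_n\), with each conjugation reversing \(\R\). This gives a map \(Q_{h\Pi}\to B'\).

The invariants in \(H^*(Q;\Q)\) of the first kind of map have as a basis the monomials \(\prod c_1(L_j)^{a_j}\) with \(\sum\lceil a_j/2\rceil\le n\). So the invariants of \(\Pi\) are the symmetric polynomials in the \(c_1(L_j)^2\), up to cohomological degree \(4n\). It follows that \(H_m(B',Q_{h\Pi};\Z)\) is finite for \(m\le4n+3\).

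Now consider the maps
\[ H^1(B';\cS)\to H^1(B';\cH)\to H^1(Q_{h\Pi};\cH)\to H^1(Q;\cH). \]
Each has a kernel of finite exponent. For the first, \(\Z\) is a summand of \(R\), and the stable Hurewicz map has kernel and cokernel of finite exponent in each degree. For the second, apply the Atiyah--Hirzebruch spectral sequence to the pair \((B',Q_{h\Pi})\). For the third, use the transfer of a finite covering. Let \(\kappa>0\) annihilate the kernel of the composite.

By Proposition \ref{prop: torsion}, the image of \(\bar o\) in the uniquely divisible group \(H^1(BT,\T'';\cH)\) comes from the relative obstruction class with fiber \(\oB T\). So the image of \(o_N\) in \(H^1(Q;\cH)\) is the image of \(\iota_*(o/N)\). This vanishes by Theorem \ref{thm: torus}, for every \(N\). Therefore \(o_N=\kappa\,o_{\kappa N}=0\).

By the exact sequence of the pair, for each \(N\) there is \(\beta_N\in H^0(\T';\cS)\) such that \(\bar o\) is the coboundary of \(N\beta_N\). The map \(W_0\to\T'\) factors through a finite complex \(W_1\) with finite reduced homology. To construct it, first attach cells to make \(W_0\) simply connected. Then repeatedly attach a cell along a sphere representing a nonzero rational homology class of lowest positive degree. Such a sphere can be chosen null in \(\T'\), whose homotopy groups are torsion, and each step lowers the total Betti number.

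Since the fibers of \(\cS\) are connected, \(H^0(W_1;\cS)\) has finite exponent. Taking \(N\) to be this exponent, we see that \(N\beta_N\) vanishes on \(W_0\). So \(\bar o\) vanishes on \((W,W_0)\).
\end{proof}

\subsection{Proof of the converse}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let \(S'\) be the simply connected formal rational space with cohomology \(\Q[p_1,\dots,p_n]/(\text{degree}>4n)\), mapped to \(B'_\Q\) by the classes \(p_j\). If \(q\) is even, let \(S''\to B_\Q\) be the rational \(q\)-sphere with nonzero Euler class and zero Pontryagin classes. If \(q\) is odd, let \(S''\) be a point. The wedge \(S'\vee S''\) has \(A_q\) as a model. By \cite{BG}, Bott's condition says that \(X\to B_\Q\) factors through this wedge up to homotopy. So the classifying map factors through the homotopy pullback
\[ Z=(S'\vee S'')\times_{B_\Q}B. \]

Put \(Z'=S'\times_{B'_\Q}B'\) and \(Z''=S''\times_{B_\Q}B\). These contain \(\T'\) and \(\T\) as fibers. The map from the homotopy pushout \(Z'\cup_{\T'}Z''\) to \(Z\) is an equivalence. Indeed, both spaces are simply connected, both map to \(B\) by mod \(p\) homology equivalences, and both map to \(S'\vee S''\) by rational equivalences.

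The integral homology of \((Z',\T')\) is the reduced rational homology of \(S'\), and vanishes above degree \(4n\). As both spaces are simply connected, we may take \(Z'\) to be obtained from \(\T'\) by attaching cells of dimension at most \(4n+1\). In the same way, \(Z''\) is obtained from \(\T\) by attaching cells of dimension at most \(q+1\).

The lift \(\phi\) extends over \(Z''\) by \eqref{eq: connectivity}. The finite complex \(X\) maps into \(Z''\cup W\) for some finite subcomplex \(W\subset Z'\). Proposition \ref{prop: cells}, with \(W_0=W\cap\T'\), extends the lift over \(W\).
\end{proof}

\section{Applications}

\subsection{Foliated spheres}

\begin{proof}[Proof of Theorem \ref{thm: spheres}]
Consider the bundle over \(\Sigma\SO(q)\) whose clutching function is the identity. If \(q\le2\), it lifts by \eqref{eq: connectivity}. Let \(q\ge3\). A suspension is formal and has trivial cup products, and every relation in \(A_q\) is decomposable; for even \(q\) this uses \(p_{q/2}=e^2\). So the bundle satisfies Bott's condition, and lifts by Theorem \ref{thm: main}.

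The adjoint of a based lift is a homotopy section of the middle map in the fibration sequence
\[ \Omega F\Gamma_q\to\Omega B\Gamma_q^+\to\SO(q)\to F\Gamma_q. \]
The last map is therefore null. Loop multiplication gives the product decomposition.
\end{proof}

\subsection{Plane fields and flat bundles}

\begin{proof}[Proof of Corollary \ref{cor: plane fields}]
Bott's condition is sufficient, by Theorem \ref{thm: main} and Thurston's existence theorem \cite{Th2}. The vanishing of the Pontryagin ring above degree \(2q\) is necessary, by \cite{Bott}.

For (1), we check that this vanishing implies Bott's condition. A map from a polynomial algebra with zero differential is determined up to homotopy by its effect on cohomology. This settles the case of formal \(M\). If \(q=3\), then \(S'\) is the rational \(4\)-sphere. It is the fiber of the squaring map \(K(\Q,4)\to K(\Q,8)\), so the condition reads \(p_1^2=0\).

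For (2), suppose that \(\xi\) is normal to a foliation. The Pontryagin forms of a Bott connection give Bott's condition over \(\R\). Let \(\Q[p_1,\dots,p_n]\otimes\Lambda(x_\mu)\) be a relative minimal model of \(A_q\). The generators \(x_\mu\) have degree at least \(2q+1\). Fix rational forms representing the Pontryagin classes. Over either field, the condition asks for images of the \(x_\mu\) compatible with the differential.

For generators of degree at most \(4q\), the differentials contain no products of the \(x_\mu\). So the equations form an inhomogeneous linear system over \(\Q\), which has a rational solution because it has a real one. The remaining generators meet no obstruction, since \(M\) has no cohomology above degree \(4q+1\).
\end{proof}

The Mather--Thurston theorem, in the form given in \cite[Section 1.2]{Me1}, concerns a smooth bundle with closed fiber over a closed oriented manifold. It says that the bundle is cobordant to a flat one if its vertical tangent bundle is normal to a Haefliger structure. Theorem \ref{thm: main} thus has one more consequence.

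\begin{corollary}
A smooth oriented bundle over a closed oriented manifold, with closed fiber of dimension at least three, is cobordant to a flat bundle if its vertical tangent bundle satisfies Bott's condition.
\end{corollary}

\subsection{What remains}
In even codimension, Theorem \ref{thm: main} is not a full converse. Bott's theorem permits Pontryagin classes of degree \(2q\), as well as products with the Euler class, and our hypothesis excludes them. In odd codimension, the only oriented bundles left undecided are those that satisfy Bott's condition over \(\R\) but not over \(\Q\). We do not know whether any exist. On a manifold they would require \(q\ge5\), dimension greater than \(4q+1\), and the failure of formality.

\end{document}
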